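\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\cov}{\operatorname{covol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cond}{\mathfrak f}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\pfof}[1]{\medskip\noindent{\bf Proof of #1: }}
\title{Exponential growth of torsion\\ on abelian varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

Mathematics Subject Classification: 11G10, 14K15, 14D07, 14C22.

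\section{Introduction}

Let $B$ be a smooth projective complex curve of genus $\gamma$ and gonality $d$, and let $K=\C(B)$. Let $A$ be a $g$-dimensional abelian variety over $K$ which is \emph{traceless}, i.e.\ whose $K/\C$-trace is zero. The geometric torsion conjecture asks for a bound on $\#A(K)_\tors$ in terms of $g$ and $K$ alone. Full level structures were bounded by Nadel [N] and Hwang and To [HT], and the case of real multiplication is due to Bakker and Tsimerman [BT]. Looper and Yap [LY] recently proved the conjecture, with an inexplicit bound.

This leaves the question of how large the torsion can be. Gao and Gu [GG] obtained the bound $c_0(g)(\gamma+1)^{16g}$, with $\log c_0(g)$ of order $g^3$, when no factor of $A$ has good reduction everywhere. In general their bound has a further factor which is triply exponential in $g$. They report that work of Gu [Gu] lowers this factor to $\exp\exp O(g\log g)$ for fixed $K$, and a factor polynomial in $\gamma$ is obtained in [DA]. In the other direction, powers of an elliptic curve give $25^g$ torsion points over every $K$.

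We prove that the true growth in $g$ is exponential.

\begin{thm}\label{main}
Every traceless abelian variety $A$ of dimension $g$ over $K$ satisfies
$$\#A(K)_\tors\le\bigl(10^7(\gamma+1)\log^2(\gamma+3)\bigr)^g
\quad\text{and}\quad \#A(K)_\tors\le 10^{7gd}.$$
In particular $\#A(K)_\tors\le10^{7g}$ for $K=\C(t)$.
\end{thm}

Nothing is assumed about polarizations or reduction. The exponent $g+o(1)$ of $\gamma$ cannot be lowered below $2g/3$ (see \ref{sharp}).

The theorem also bounds the torsion of the N\'eron--Severi group of a smooth projective variety $X$, which is dual to $H_1(X,\Z)_\tors$. Explicit bounds for this group were given by Kweon [K] and, using Lefschetz pencils, by Gu [Gu]. The following ones have the optimal order of growth, already for surfaces.

\begin{cor}\label{ns}
Let $X$ be a smooth complex projective variety of dimension $n\ge2$.

1) If $X$ carries a big, globally generated line bundle of sectional genus $g$, then $\#H_1(X,\Z)_\tors\le10^{7g}$.

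2) If $X$ is of general type, then $\log\#H_1(X,\Z)_\tors\le c(n)\vol(K_X)$, where $c(n)$ depends only on $n$. For a minimal surface of general type, $\#H_1(X,\Z)_\tors\le10^{70K_X^2+7}$.
\end{cor}

Here is the plan of the proof of \ref{main}. To a lattice in a Hermitian space we attach a number $\psi\in[-\infty,0]$, the logarithm per lattice point of a Gram determinant of Gaussians. In a family of abelian varieties, $\psi$ is subharmonic up to half the curvature of the Hodge bundle. It is finite if the lattice is sparse in every rational complex subspace, and very negative if the lattice is dense in a subspace which is almost complex (see \ref{lower}, \ref{upper}). A large rational torsion group produces lattices of the first kind at a general point and of the second kind near each bad fibre. Counting the resulting logarithmic poles gives (see \ref{cond})

\begin{pro}
If $A$ is traceless and simple over $K$, with stable Faltings height $h$ and conductor of degree $\cond$, then
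$$h\ \ge\ \frac{(\#A(K)_\tors)^{1/2g}-600}{4800}\cdot\cond .$$
\end{pro}

By the Arakelov inequality, large torsion then forces $h\le2g(\gamma-1)$. A second use of $\psi$, along the diagonal of a power of $B$, bounds the torsion in terms of $h/g$.

Playing local gains at the bad places against the Arakelov inequality is the strategy of [HS], [LY] and [GG], and the passage to gonality by Weil restriction is in [LY]. For lower bounds on $h$ by degeneration data, see also [JS]. The finiteness of $\psi$ comes from testing theta functions on a finite subgroup, with a degree condition ensuring maximal rank. A B\'ezout argument gives such a test at the cost of a factor $g!$ ([I], 3.2); we avoid this factor by using a theorem of Jiang [J]. Gaussians on lattices were related to positivity on complex tori in [LW], and \ref{upper} is an estimate in the style of Laurent's interpolation determinants [La].

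\medskip\noindent{\bf Notation:} We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that $dd^c\log|s|^2=\delta_0$.

$(E,\omega)$ is a real symplectic space of dimension $2n$, and $J$ is a compatible complex structure. It defines the norm $|u|^2=\omega(u,Ju)$ and a Hermitian form $H$ on $(E,J)$.

$F\subset E_\C$ is the kernel of the $\C$-linear extension $\iota:E_\C\to(E,J)$ of the identity. For the Hermitian extension of the norm to $E_\C$, we have $|\iota(\xi)|=\sqrt2\dist(\xi,F)$.

Covolumes are Euclidean. If a $J$-stable subspace $Y$ of complex dimension $b>0$ is spanned by vectors of a lattice $\Lambda$, we put $\rho(\Lambda,Y)=\cov(\Lambda\cap Y)^{1/b}$. This number depends on $\omega$ but not on $J$, and $\rho(t\Lambda,Y)=t^2\rho(\Lambda,Y)$.

\section{The determinant of a lattice}

Let $\mathcal F$ be the Fock space of entire functions on $(E,J)$ which are square integrable against $e^{-\pi|z|^2}$. The functions $\varphi_u(z)=e^{\pi H(z,u)-\pi|u|^2/2}$, $u\in E$, are linearly independent unit vectors, and (see [F], Chapter 1)
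$$\langle f,\varphi_u\rangle=f(u)e^{-\pi|u|^2/2},\qquad
\langle\varphi_u,\varphi_v\rangle=e^{-\pi|u-v|^2/2+i\pi\omega(u,v)}.$$
For a finite set $\Sigma\subset E$, let $D(\Sigma)\in(0,1]$ be the Gram determinant of the $\varphi_u$, $u\in\Sigma$. Translating $\Sigma$ conjugates the Gram matrix by a diagonal unitary matrix, so it does not change $D(\Sigma)$.

\begin{defn}
For a lattice $\Lambda\subset E$, put
$$\psi(\Lambda,J)=\inf_\Sigma\frac{\log D(\Sigma)}{\#\Sigma}\in[-\infty,0],$$
where $\Sigma$ runs over the nonempty finite subsets of $\Lambda$.
\end{defn}

We need two estimates for $\psi$, with constants independent of $n$.

\begin{pro}\label{lower}
Suppose that a positive real multiple of $\omega$ is integral on $\Lambda$, and that $\rho(\Lambda,Y)\ge6$ for every nonzero $J$-stable subspace $Y$ spanned by vectors of $\Lambda$. Then $\psi(\Lambda,J)>-\infty$.
\end{pro}

\begin{pro}\label{upper}
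Let $W\subset E$ be a real subspace of dimension $k>0$ in which $\Lambda\cap W$ is a lattice of covolume $v$. Let $\sigma_1,\dots,\sigma_k\in[0,\sqrt2]$ be the singular values of $\iota|_{W_\C}$. If $w_1,\dots,w_k\ge1$ satisfy $\sigma_j^2e^{w_j}\le2e$, then
$$\psi(\Lambda,J)\le-\frac{k}{127}\Bigl(\frac{w_1\cdots w_k}{v}\Bigr)^{2/k}+\frac12\sum_jw_j .$$
\end{pro}

The choice $w_j=1$ is always allowed. We begin with the formal properties of $\psi$. Part 1) below is the argument of prediction theory (compare [HL]).

\begin{lemma}\label{psh}
Identify $\Lambda$ with $\Z^{2n}$, ordered lexicographically. Let $\delta$ be the distance from $\varphi_0$ to the span of the $\varphi_v$ with $v<0$, and let $\Sigma_j=\{0,\dots,2^j-1\}^{2n}$.

1) $\psi(\Lambda,J)=\log\delta^2$, and this is the decreasing limit of $(\#\Sigma_j)^{-1}\log D(\Sigma_j)$.

2) Let $J_x$ be a family over a connected complex manifold, with $F_x$ varying holomorphically, and let $\lambda$ be the first Chern form of the Hermitian bundle $F$. Then $x\mapsto\psi(\Lambda,J_x)$ is either identically $-\infty$, or quasi-plurisubharmonic with $dd^c\psi+\frac12\lambda\ge0$.
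\end{lemma}

\pf 1) By Gram--Schmidt,
$$D(\Sigma)=\prod_{u\in\Sigma}\dist\bigl(\varphi_u,\ \mathrm{span}\{\varphi_v:v\in\Sigma,\ v<u\}\bigr)^2.$$
By translation invariance each factor lies in $[\delta^2,1]$, so $\psi\ge\log\delta^2$. Given $\eta>\delta$, choose a finite set $P$ of negative vectors such that $\varphi_0$ is within $\eta$ of the span of the $\varphi_v$, $v\in P$. All but $o(\#\Sigma_j)$ points $u\in\Sigma_j$ satisfy $u+P\subset\Sigma_j$, and their factors are at most $\eta^2$. So the sequence tends to $\log\delta^2$. It decreases by Fischer's inequality $D(\Sigma\sqcup\Sigma')\le D(\Sigma)D(\Sigma')$, since $\Sigma_{j+1}$ is a disjoint union of translates of $\Sigma_j$.

2) Take coordinates $(p,q)$ on $E$ with $\omega=\sum dp_i\wedge dq_i$. Then $F_x=\{(p,\tau p)\}$, where $\tau=\tau(x)$ is holomorphic with values in the Siegel half space, and $\lambda=-dd^c\log\det\im\tau$. For $u=(p,q)$ put
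$$f_{u,\tau}(t)=\exp\bigl(2\pi i\,q\cdot t-\pi i\,p\cdot q+\pi i\,(t-p)\cdot\tau(t-p)\bigr)\in L^2(\R^n).$$
A Gaussian integral shows that, up to complex conjugation,
$$\langle f_{u,\tau},f_{v,\tau}\rangle=\det(2\im\tau)^{-1/2}\langle\varphi_u,\varphi_v\rangle .$$
Hence
$$\frac{\log D(\Sigma)}{\#\Sigma}-\frac12\log\det(2\im\tau)=\frac1{\#\Sigma}\log\Bigl\|\bigwedge_{u\in\Sigma}f_{u,\tau}\Bigr\|^2 .$$
The right side is plurisubharmonic, because the wedge product is a holomorphic function of $\tau$ with values in a fixed Hilbert space. Now take the decreasing limit in 1). $\Box$

\medskip
The next statement is the main theorem of [J]. There the conclusion is that the basepoint-freeness threshold of $\ell$ is less than $1$; we have spelled this out as in [JP], Section 8.

\begin{thm}[Jiang]\label{jiang}
Let $\ell$ be an ample $\Q$-divisor class on a complex abelian variety $X$. Suppose that $(\ell^b\cdot Y)>(2b)^b$ for every abelian subvariety $Y$ of dimension $b>0$. Then for all sufficiently divisible $m$ there is a line bundle $L$ of class $m^2\ell$ with $H^1(X,L\otimes\mathcal I_{X[m]})=0$.
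\end{thm}

\pfof{\ref{lower}} Choose $t$ with $2e/6<t<1$ such that $t\omega$ is rational on $\Lambda$. It defines an ample class $\ell$ on $X=E/\Lambda$. The abelian subvariety defined by a subspace $Y$ has degree
$$b!\,t^b\rho(\Lambda,Y)^b>b!\,(2e)^b>(2b)^b .$$
By \ref{jiang}, some line bundle of class $m^2\ell$ has a section which vanishes on $X[m]\setminus\{0\}$ and not at $0$. Let $f_1$ be the corresponding canonical theta function, evaluated at $z/m$. Then $f_1(0)\ne0$, $f_1$ vanishes on $\Lambda\setminus m\Lambda$, and $|f_1(z)|^2e^{-t\pi|z|^2}$ is bounded.

We may take $m$ so large that the Gram matrix of the $\varphi_u$, $u\in m\sqrt{1-t}\,\Lambda$, is within $1/2$ of the identity in operator norm. Then some $f_2\in\mathcal F$ vanishes at all these points except $0$. The function $f_1(z)f_2(\sqrt{1-t}\,z)$ belongs to $\mathcal F$. It is orthogonal to $\varphi_v$ for all $v\in\Lambda\setminus\{0\}$, but not to $\varphi_0$. So $\delta>0$, and \ref{psh} 1) applies. $\Box$

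\pfof{\ref{upper}} Let $R>0$. By averaging over centres, some ball of radius $R$ in $W$ meets $\Lambda$ in a set $\Sigma$ of cardinality
$$m\ge\vol(\text{ball})/v\ge(2R/\sqrt k)^k/v .$$
Translate $\Sigma$ so that the centre is $0$. By the singular value decomposition, $\iota(W_\C)$ embeds isometrically in $\C^k$ in such a way that $u\in W$ has coordinates $z_j=\sigma_j\xi_j$ with $\sum|\xi_j|^2=|u|^2$. Thus $\sum e^{w_j}|z_j|^2\le2eR^2$ on $\Sigma$.

We may compute $D(\Sigma)$ in the Fock space of $\C^k$. In its orthonormal basis of monomials, the coefficients $c_\alpha(u)$ of $\varphi_u$ satisfy
$$|c_\alpha(u)|^2=\prod_je^{-\pi|z_j|^2}\frac{(\pi|z_j|^2)^{\alpha_j}}{\alpha_j!},\qquad\alpha\in\Z_{\ge0}^k .$$
Therefore
$$\sum_\alpha e^{w\cdot\alpha}|c_\alpha(u)|^2=\exp\Bigl(\pi\sum_j(e^{w_j}-1)|z_j|^2\Bigr)\le e^{2\pi eR^2}.$$
Let $\mu$ be the average of the $m$ smallest values of $w\cdot\alpha$, counted with multiplicity. We use the Cauchy--Binet formula twice and then Hadamard's inequality. With $I$ running over the sets of $m$ exponents,
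\begin{align*}
D(\Sigma)&=\sum_I\bigl|\det(c_\alpha(u))_{\alpha\in I,u\in\Sigma}\bigr|^2\\
&\le e^{-m\mu}\sum_I\bigl|\det(e^{w\cdot\alpha/2}c_\alpha(u))_{\alpha\in I,u\in\Sigma}\bigr|^2\le e^{-m\mu+2\pi eR^2m}.
\end{align*}
For $\beta>0$, Jensen's inequality and $1-e^{-x}\ge xe^{-x/2}$ give
$$me^{-\beta\mu}\le\sum_\alpha e^{-\beta w\cdot\alpha}\le\prod_j\frac{e^{\beta w_j/2}}{\beta w_j}.$$
Taking $\beta=e(m\prod w_j)^{-1/k}$, we get $\mu\ge\frac ke(m\prod w_j)^{1/k}-\frac12\sum w_j$. So, with $Z=(\prod w_j/v)^{1/k}$,
$$\psi\le-\frac{2\sqrt k}{e}RZ+2\pi eR^2+\frac12\sum w_j .$$
For $R=\sqrt kZ/(2\pi e^2)$ the first two terms add up to $-kZ^2/(2\pi e^3)$, and $2\pi e^3<127$. $\Box$

\section{Height and conductor of $A$}

In this section $A$ is traceless and simple over $K$, of dimension $g>0$. Extend it to a polarized abelian scheme over $U=B\setminus S$, with $S$ finite. On the universal cover $\tilde U$ we have a fixed lattice $V=H_1(A_x,\Z)$, the polarization $\omega$, and complex structures $J_x$ on $V_\R$, with $F_x$ holomorphic in $x$. Let $\Gamma\subset\mathrm{Sp}(V)$ be the monodromy group.

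We recall two facts from [D1], Section 4. Tracelessness is equivalent to $V^\Gamma=0$. Also, a $\Gamma$-invariant rational subspace which is stable under all $J_x$ comes from an abelian subvariety over $K$, so here it is $0$ or $V_\R$.

The group $G=A(K)_\tors$ equals $(V_\Q/V)^\Gamma$. Write $G=V'/V$, where $V'\subset V_\Q$ is a lattice. Then
\begin{equation}\label{fix}
(T-1)V'\subset V\quad\text{for all }T\in\Gamma .
\end{equation}
Put
$$M=(\#G)^{1/g},\qquad\chi=\cov(V)^{1/g},\qquad V^\sharp=\{u\in V_\R:\omega(u,V')\subset\Z\}.$$
Then $\cov(V')=(\chi/M)^g$ and $\cov(V^\sharp)=(M/\chi)^g$.

The Chern form $\lambda$ of $F$ is semipositive on $U$, and has finite mass by the Schwarz lemma. Put
$$h=\int_U\lambda,\qquad\cond=\sum_{q\in S}k_q,\qquad k_q=\operatorname{rank}(T_q-1),$$
where $T_q$ is the local monodromy at $q$. These are the stable Faltings height and the degree of the conductor. Our aim is

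\begin{pro}\label{cond}
$4800\,h\ge(\sqrt M-600)\,\cond$.
\end{pro}

The proof requires three lemmas. The first uses the canonical destabilizing sublattice of Stuhler and Grayson [Gr].

\begin{lemma}\label{finite}
Consider either

a) $l=1$ and $\Lambda=V$ or $\Lambda=V^\sharp$ in $E=V_\R$, or

b) $l\ge2$ and $\Lambda=V^l+\{(v,\dots,v):v\in V'\}$ in $E=V_\R^l$.

\noindent Choose $t>0$ with $\rho(t\Lambda,E)=6$. Then $\psi(t\Lambda,J_{x_1}\oplus\dots\oplus J_{x_l})$ descends to a function $\psi$ on $U^l$. It is not identically $-\infty$, and $dd^c\psi+\frac12\sum_i\mathrm{pr}_i^*\lambda\ge0$.
\end{lemma}

\pf By (\ref{fix}), $\Lambda$ is invariant under $\Gamma^l$, so $\psi$ descends. By \ref{lower} and \ref{psh}, it is enough to find one point at which $\rho(\Lambda,Y)\ge\rho(\Lambda,E)$ for all nonzero complex rational subspaces $Y$.

A given rational subspace is complex along a closed analytic subset of $\tilde U^l$. We choose a point outside all those subsets which are proper. The rational subspaces which are complex at this point are complex everywhere, so they are permuted by $\Gamma^l$.

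Among them $\rho(\Lambda,Y)$ attains a minimum, since only finitely many sublattices have covolume below a given bound. The sum of two minimizers is a minimizer, because
$$\cov(\Lambda\cap(Y+Y'))\cov(\Lambda\cap Y\cap Y')\le\cov(\Lambda\cap Y)\cov(\Lambda\cap Y').$$
So there is a largest minimizer $Y$, and it is $\Gamma^l$-invariant. In case a), simplicity gives $Y=E$.

In case b), each projection of $Y$ to a factor is $0$ or $V_\R$. If the $i$-th projection is $V_\R$, then $Y$ contains the subspace $\sum_{T\in\Gamma}(T-1)V_\R$ of the $i$-th factor. This is the whole factor, since its $\omega$-orthogonal is $V_\R^\Gamma=0$. Hence $Y=V_\R^I$ for a set of indices $I$. If $Y\ne E$, then $\Lambda\cap Y=V^I$, so $\rho(\Lambda,Y)=\chi\ge\chi M^{-1/l}=\rho(\Lambda,E)$. In both cases the minimum is $\rho(\Lambda,E)$. $\Box$

\begin{lemma}\label{poles}
Let $s$ denote a local coordinate centred at the point in question.

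1) Let $u\le0$ be quasi-subharmonic on $U$, not identically $-\infty$, with $dd^cu+\lambda\ge0$. If $u\le\kappa_q\log|s|^2$ near each $q\in S$, with $\kappa_q\ge0$, then $\sum\kappa_q\le h$.

2) Let $u\le0$ be quasi-plurisubharmonic on $U^l$, not identically $-\infty$, with $dd^cu+\frac12\sum\mathrm{pr}_i^*\lambda\ge0$. If $p\in U$ and $u\le\kappa\log\max_i|s_i|^2$ near $(p,\dots,p)$, then $\kappa\le lh/2$.
\end{lemma}

\pf Fix $p\in U$, regard $\lambda$ as a measure on $B$, and solve $dd^c\Phi=h\delta_p-\lambda$ on $B$. The function $\Phi$ is smooth on $U\setminus\{p\}$, and $\Phi=h\log|s|^2+O(1)$ near $p$. Away from $p$ it is superharmonic, hence bounded below near $S$.

1) The function $u-\Phi$ is subharmonic on $U\setminus\{p\}$ and at most $\kappa_q\log|s|^2+O(1)$ near $q$. So it extends across $S$, and $dd^c(u-\Phi)\ge\sum\kappa_q\delta_q-h\delta_p$ on $B$. The left side has total mass zero.

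2) Put $u'=u-\frac12\sum\Phi(x_i)$. In each variable separately, $u'$ is subharmonic or identically $-\infty$ on $U\setminus\{p\}$. It is bounded above near $S$, so it extends across $S$. Fix a point $x\in(U\setminus\{p\})^l$ with $u'(x)$ finite. For small $\varepsilon$, apply the maximum principle outside the disc $|s|<\varepsilon$, one variable at a time. This gives
$$u'(x)\le\max_{|s_1|=\dots=|s_l|=\varepsilon}u'\le(\kappa-lh/2)\log\varepsilon^2+O(1).$$
Now let $\varepsilon\to0$. $\Box$

\medskip
Next we fix $q\in S$ and write $s=e^{2\pi iz}$, $y=\im z$, $T=T_q$ and $k=k_q$, with the convention $F_{z+1}=TF_z$. Estimates are for $0\le\operatorname{Re}z\le1$ and $y\to\infty$, and use the norm defined by $J_z$. The letter $c$ denotes constants which may depend on $A$ and $q$. Put $W=(T-1)V_\R$, and let $\Delta$ be the product of the nonzero singular values of $T-1$.

\begin{lemma}\label{local}
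There are roots of unity $\zeta_1,\dots,\zeta_g$ with the following properties. Number them so that $\zeta_j\ne1$ exactly for $j\le a$, and $\zeta_j=e^{\pm2\pi i\theta_j}$ with $\frac12\ge\theta_1\ge\dots\ge\theta_a>0$.

1) $F_z$ has a holomorphic frame $b_1,\dots,b_g$ with $b_j(z+1)=\zeta_j^{-1}Tb_j(z)$ and $y^{-c}\|\xi\|\le|\sum\xi_jb_j|\le y^c\|\xi\|$ for $\xi\in\C^g$.

2) We have $2a\le k$. For $j\le a$, the $j$-th smallest singular value of $\iota|_{W_\C}$ is $O(y^ce^{-2\pi\theta_jy})$.

3) $\Delta\le(1+o(1))\,y^{2a-k}\prod_{j\le a}(2\pi\theta_j)^2$.
\end{lemma}

\pf Write $T=T_0e^N$, where $T_0$ has finite order and commutes with $N$, and $N^2=0$. We use Schmid's nilpotent orbit theorem ([S], 4.9). It says that $e^{-zN}F_z$ is holomorphic in a root of $s$, with a limit $F_\infty$ at $s=0$. It also says that for $y\ge y_0$ the subspace $e^{zN}F_\infty$ defines a compatible complex structure, whose invariant distance from $J_z$ tends to $0$. So the two norms agree up to a factor $1+o(1)$. Since $e^{-(z+1)N}F_{z+1}=T_0e^{-zN}F_z$, we have $T_0F_\infty=F_\infty$.

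Choose symplectic coordinates $(p,q)$ in which the Lagrangian $\{p=0\}$ contains the image of $N$. Then $N(p,q)=(0,Qp)$ with $Q$ real symmetric, and $e^{zN}F_\infty$ has period matrix $\tau=\tau_0+zQ$. As $Y=\im\tau$ is positive definite for $y\ge y_0$, we have $0\le(y-y_0)Q\le Y$. The norm attached to $\tau$ is given by
$$p\cdot Yp+(q-\operatorname{Re}\tau\,p)\cdot Y^{-1}(q-\operatorname{Re}\tau\,p).$$
It is therefore within a factor $y^c$ of a fixed norm, and $N$ has operator norm at most $1/(y-y_0)$ for it.

1) Choose a basis $f_j$ of $F_\infty$ with $T_0f_j=\zeta_jf_j$, and a $T_0$-stable complement of $F_\infty$ in $V_\C$. Then $e^{-zN}F_z$ has a unique basis $f_j+\phi_j(z)$ with $\phi_j$ in the complement. The $\phi_j$ are holomorphic and tend to $0$, and uniqueness gives $\phi_j(z+1)=\zeta_j^{-1}T_0\phi_j(z)$. Take $b_j=e^{zN}(f_j+\phi_j)$.

2) Put $E'=(T_0-1)V_\R$ and $E''=\ker(T_0-1)$, and let $\Pi$ be the projection onto $E''$ along $E'$. Since $F_\infty$ is Lagrangian, the eigenvalues of $T_0$ are the $\zeta_j$ and the $\zeta_j^{-1}$. So $\dim E'=2a$ and $W=E'\oplus NE''$.

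For $j\le a$ we have $\Pi f_j=0$ and $\Pi\phi_j(z+1)=\zeta_j^{-1}\Pi\phi_j(z)$. Since $\phi_j\to0$, the Fourier expansion of $\Pi\phi_j$ shows that it is $O(e^{-2\pi\theta_jy})$ in a fixed norm. Hence $|\Pi b_j|=O(y^ce^{-2\pi\theta_jy})$. The vector $u_j=b_j-\Pi b_j$ lies in $W_\C$, and $|\iota(u_j)|\le\sqrt2|\Pi b_j|$. By 1), the $u_j$ also satisfy $|\sum\xi_ju_j|\ge y^{-c}\|\xi\|$. Apply the min-max principle to the span of $u_1,\dots,u_j$.

3) We may use the norm of the nilpotent orbit. For it $T_0$ is an isometry, so $E'$ and $E''$ are orthogonal. On $E'$, the determinant of $T-1$ has absolute value $\prod_{j\le a}|1-\zeta_j|^2\le\prod_{j\le a}(2\pi\theta_j)^2$. On $E''$, the map $T-1=N$ has rank $k-2a$ and norm at most $1/(y-y_0)$. $\Box$

\pfof{\ref{cond}} We may assume $\sqrt M>600$. Let $\psi_1,\psi_2$ be the functions on $U$ given by \ref{finite} for the lattices
$$\Lambda_1=\sqrt{6/\chi}\;V,\qquad\Lambda_2=\sqrt{6\chi/M}\;V^\sharp .$$
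Fix $q\in S$ with $k=k_q>0$, and put $v_i=\cov(\Lambda_i\cap W)$.

Let $\bar V'$ be the image of $V'$ in $V_\R/\ker(T-1)$, with the quotient norm. By (\ref{fix}), $T-1$ maps $\bar V'$ into $V\cap W$, so
$$\cov(V\cap W)\le\Delta\cov(\bar V').$$
Since $T$ is symplectic, $\omega$ identifies $W$ isometrically with the dual of $V_\R/\ker(T-1)$. Under this identification $V^\sharp\cap W$ is the dual lattice of $\bar V'$, so its covolume is $1/\cov(\bar V')$. Hence
\begin{equation}\label{dual}
v_1v_2\le(36/M)^{k/2}\Delta .
\end{equation}

Put $w_j=2\pi\theta_jy$ for $j\le a$ and $w_j=1$ for $a<j\le k$. By \ref{local} 2), these weights are allowed in \ref{upper} for large $y$, and $\sum w_j\le\pi ky/2+k$. By (\ref{dual}) and \ref{local} 3), their product $P$ satisfies
$$\Bigl(\frac{P^2}{v_1v_2}\Bigr)^{1/k}\ge(1-o(1))\frac{\sqrt M}{6}\,y .$$
Add the bounds of \ref{upper} for $\Lambda_1$ and $\Lambda_2$, and use the inequality of the means:
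$$\psi_1+\psi_2\le-\frac{2k}{127}\Bigl(\frac{P^2}{v_1v_2}\Bigr)^{1/k}+\sum w_j
\le-ky\Bigl(\frac{\sqrt M}{381}-\frac\pi2-o(1)\Bigr).$$
Now $\log|s|^2=-4\pi y$ and $\pi/1200<1/381$. So near $q$,
$$\psi_1+\psi_2\le k_q\,\frac{\sqrt M-600}{4800}\,\log|s|^2 .$$
This also holds when $k_q=0$. Apply \ref{poles} 1) to $u=\psi_1+\psi_2$. $\Box$

\medskip
We shall combine \ref{cond} with the Arakelov inequality of Faltings and Deligne [D2]. We need the form in which each bad place is weighted by $k_q$, so we include the standard argument.

\begin{pro}\label{arak}
$h\le g(\gamma-1)+\cond/2$.
\end{pro}

\pf At $q\in S$, write $\zeta_j=e^{2\pi i\alpha_j}$ with $-1<\alpha_j\le0$. By \ref{local} 1), the $s^{\alpha_j}b_j$ form a single-valued frame of $F$ near $q$. These frames extend $F$ to a bundle $\bar F$ on $B$. The logarithm of the norm of their determinant is $(\sum\alpha_j)\log|s|+O(\log y)$. So the Poincar\'e--Lelong formula gives $\deg\bar F=h-\sum_q\sum_j\alpha_j\ge h$, and by Riemann--Roch
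$$h^0(\bar F\otimes K_B)\ge h+g(\gamma-1).$$

Let $j:U\to B$ be the inclusion. As $\alpha_j>-1$, the sections of $\bar F\otimes K_B$ are square integrable holomorphic $1$-forms with values in $F$. By Zucker's theorem ([Z], 7.12), such forms inject into the top piece of the Hodge structure on $H^1(B,j_*V_\C)$, which has three pieces. The bottom piece is its conjugate, so
$$2h^0(\bar F\otimes K_B)\le\dim H^1(B,j_*V_\C).$$
Finally, $H^0$ and $H^2$ of $j_*V_\C$ vanish, since $V^\Gamma=0$ and $V_\C$ is self-dual. The Euler characteristic then gives $\dim H^1(B,j_*V_\C)=2g(2\gamma-2)+\cond$. $\Box$

\section{Torsion of $A$}

We keep the assumptions of Section 3 for one more estimate, which does not involve the bad fibres.

\begin{pro}\label{diag}
For every integer $l\ge2$ we have $M^{1-1/l}\le191\,l\,(1+lh/g)$.
\end{pro}

\pf Let $\psi$ be the function on $U^l$ given by \ref{finite} b). Here $t^2=6M^{1/l}/\chi$. Fix $p\in U$, and consider points near $(p,\dots,p)$, with $\varepsilon=\max|s_i|\to0$.

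Let $W\subset V_\R^l$ be the diagonal, so that $k=2g$. The lattice $\Lambda\cap W$ is the diagonal copy of $V'$. Hence
$$\cov(t\Lambda\cap W)=(1+o(1))\,\nu^g,\qquad\nu=lt^2\chi/M=6l\,M^{1/l-1}.$$
For $\xi\in F_p$, the vector $(\xi,\dots,\xi)\in W_\C$ is at distance $O(\varepsilon|\xi|)$ from $\bigoplus F_{x_i}$. So $g$ of the singular values of $\iota|_{W_\C}$ are $O(\varepsilon)$. In \ref{upper} we give these the weight $\log\varepsilon^{-2}-c$, and the others the weight $1$. We obtain
$$\psi\le g\Bigl(\frac{2}{127\nu}-\frac12-o(1)\Bigr)\log\varepsilon^2 .$$
By \ref{poles} 2), $\dfrac2{127\nu}-\dfrac12\le\dfrac{lh}{2g}$. Substituting the value of $\nu$ gives the claim. $\Box$

\pfof{\ref{main}} An exact sequence $0\to A_1\to A\to A_2\to0$ over $K$ gives
$$\#A(K)_\tors\le\#A_1(K)_\tors\cdot\#A_2(K)_\tors,$$
and $A_1,A_2$ are traceless if $A$ is. So a bound $C^g$, with $C$ depending only on $K$, need only be proved for $A$ simple over $K$. We must then show that $M\le C$.

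Suppose $\gamma=0$. If $\sqrt M\ge3000$, then $\cond/2\le h$ by \ref{cond}, and \ref{arak} gives $h\le h-g$. So $M<9\cdot10^6$. This proves both bounds for $K=\C(t)$.

For general $K$, choose a subfield $\C(t)$ with $[K:\C(t)]=d$. The Weil restriction of $A$ to $\C(t)$ has dimension $gd$ and the same rational points. Its monodromy representation is induced from that of $A$, so it is traceless. This proves the bound $10^{7gd}$.

Now suppose $\gamma\ge1$. Put $L=\log(\gamma+3)$ and $M_0=10^7(\gamma+1)L^2$, and assume $M>M_0$. Since $M_0>5400^2$, \ref{cond} gives $\cond\le h$, and then \ref{arak} gives $h\le2g(\gamma-1)$. By \ref{diag},
$$M^{1-1/l}\le382\,l^2\gamma\quad\text{for all }l\ge2 .$$
Taking $l=\lceil\log M\rceil$, we get $M/(1+\log M)^2\le382e\gamma<1100\gamma$. But the function $x/(1+\log x)^2$ increases for $x\ge e$, and $1+\log M_0\le15L$. So $M/(1+\log M)^2\ge10^7(\gamma+1)/225$, a contradiction. $\Box$

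\pfof{\ref{ns}} 1) Let $L$ be the line bundle and $D\in|L|$ a general member. The inverse image of $D$ in any connected finite \'etale cover of $X$ is big and nef, hence connected. So $H_1(D,\Z)\to H_1(X,\Z)$ is onto. If $n\ge3$, Kawamata--Viehweg vanishing gives $H^1(\mathcal O_X)\simeq H^1(\mathcal O_D)$. The kernel of the surjection is then finite, so torsion maps onto torsion. By induction we may assume $n=2$.

Blowing up the base points of a general pencil in $|L|$ gives a fibration in curves of genus $g$ over $\mathbb P^1$, and does not change $H_1$. Let $V=H_1(D,\Z)$, with monodromy group $\Gamma$ and coinvariants $V_\Gamma$. The surjection $V\to H_1(X,\Z)$ factors through $V_\Gamma$. By the invariant cycle theorem ([D1], 4.1.1), $V_\Gamma\to H_1(X,\Z)$ has finite kernel. It therefore suffices to bound $(V_\Gamma)_\tors$.

Put $\bar V=V/V^\Gamma$. It is the homology of a quotient $\bar A$ of the generic Jacobian. Since the monodromy is semisimple ([D1], 4.2.6), $\bar A$ is traceless and $V^\Gamma$ injects into $V_\Gamma$, with cokernel $\bar V_\Gamma$. So $(V_\Gamma)_\tors$ injects into $\bar V_\Gamma$. The Pontryagin dual of $\bar V_\Gamma$ is $\mathrm{Hom}(\bar V,\Q/\Z)^\Gamma$, the group of $\C(t)$-rational torsion points on the dual of $\bar A$. By \ref{main} its order is at most $10^{7g}$.

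2) On a minimal surface of general type, $4K_X$ is globally generated [Bo] and has sectional genus $10K_X^2+1$.

In dimension $n$, there is $m=m(n)$ such that $|m'K_X|$ is birational for all $m'\ge m$ [HM]. In particular $\vol(K_X)\ge m^{-n}$. Both $H_1$ and the volume are birational invariants, so we may assume that the moving part $L$ of $|mK_X|$ is globally generated. Let $C$ be the intersection of $n-1$ general members of $|L|$, and $g$ its genus. Repeated use of Kawamata--Viehweg vanishing shows that $H^0(K_X+nL)\to H^0(K_C+L|_C)$ is onto. Hence
$$g\le h^0((nm+1)K_X)\le(nm+1)^n\vol(K_X)+n .$$
The last inequality holds because a nondegenerate $n$-fold in $\mathbb P^r$ has degree at least $r+1-n$. Now apply 1). $\Box$

\begin{remark}\label{sharp}\rm
Let $t_K(g)$ be the largest order of $A(K)_\tors$ for traceless $A$ of dimension $g$. Products show that $t_K(g+g')\ge t_K(g)t_K(g')$. The modular curve $X(5)$ is rational, so $t_K(1)\ge25$ for every $K$. By \ref{main}, the limit of $t_K(g)^{1/g}$ exists and lies between $25$ and $10^7(\gamma+1)\log^2(\gamma+3)$.

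For $n\ge7$, the curve $X(n)$ has genus $\gamma\le n^3/24$. The $g$-th power of its universal elliptic curve has $n^{2g}\ge(24\gamma)^{2g/3}$ rational torsion points. So the best exponent of $\gamma$ lies between $2g/3$ and $g$, and we do not determine it. Nor does our argument give a bound of the form $(Cd)^{cg}$ in terms of the gonality.

For \ref{ns}, let $C$ be a hyperelliptic curve of genus $b\ge2$, and let $C'$ be a curve of genus $3$ with a free involution. The quotient $X$ of $C\times C'$ by the diagonal involution is a minimal surface of general type, with $K_X^2=8(b-1)$ and first Betti number $4$. The map $X\to\mathbb P^1$ has $2b+2$ double fibres, so $H_1(X,\Z)$ maps onto $(\Z/2\Z)^{2b+1}$. Hence
$$\#H_1(X,\Z)_\tors\ge2^{2b-3}=2^{K_X^2/4-1}.$$
Thus the exponential growth in \ref{ns} cannot be improved, either in $K_X^2$ or, taking $L=4K_X$, in the sectional genus.
\end{remark}

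\end{document}
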